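# The Ground State Energy of a Two-Dimensional Fermi Gas to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the ground state energy density of a dilute spin-½ Fermi gas in the plane has, in the thermodynamic limit, a complete asymptotic expansion
$$e(\rho_\uparrow,\rho_\downarrow)\sim2\pi(\rho_\uparrow^2+\rho_\downarrow^2)+4\pi\rho_\uparrow\rho_\downarrow\sum_{n\ge1}\frac{c_n(\rho_\downarrow/\rho_\uparrow)}{|\log(k_\uparrow a)|^{n}}.$$
Here $k_\uparrow$ is the larger Fermi momentum and $a$ is the scattering length. The coefficients do not depend on the potential. The result holds for repulsive radial potentials with power-law decay, including hard discs.

## 1 – Introduction

In two dimensions the effective coupling of a dilute quantum gas is an inverse logarithm of the density. It decreases so slowly that corrections of high order remain visible. One expects all of them to depend on the interaction only through its scattering length. We prove this for fermions of spin ½.

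Let $v:\mathbb R^2\to[0,\infty]$ be measurable and radial, and consider
$$H_v=\sum_i-\Delta_i+\sum_{i<j}v(x_i-x_j)$$
for $N_\uparrow+N_\downarrow$ fermions in a Dirichlet box of side $L$. We write $e(\rho_\uparrow,\rho_\downarrow)$ for the limit of the ground state energy divided by $L^2$, as $L\to\infty$ and $N_\sigma/L^2\to\rho_\sigma$. If $v$ has finite range, its scattering length is defined, for any $R$ beyond the range, by
$$\frac{4\pi}{\log(R/a)}=\min\Big\{\int_{|x|<R}\big(2|\nabla\varphi|^2+v\varphi^2\big):\ \varphi=1\text{ on }|x|=R\Big\}.\tag{1.1}$$
The minimizer is radial with values in $[0,1]$. For general $v$, $a$ is the limit of the scattering lengths of its truncations. We take $\rho_\downarrow\le\rho_\uparrow$ and set
$$k_\sigma=\sqrt{4\pi\rho_\sigma},\qquad\kappa=\rho_\downarrow/\rho_\uparrow,\qquad g=|\log(k_\uparrow a)|^{-1}.$$

**Theorem 1.1 (Main result).** *There are functions $c_n:(0,1]\to\mathbb R$, $n\ge1$, with the following property. Given $K\in\mathbb N$ and $C_0,\eta_0,\kappa_0>0$, there is $C$ such that, whenever $v$ has scattering length $a>0$ and*
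$$v(x)\le C_0a^{\eta_0}|x|^{-2-\eta_0}\quad\text{for }|x|\ge C_0a,\tag{1.2}$$
*and whenever $\kappa\ge\kappa_0$ and $k_\uparrow a<C^{-1}$, we have*
$$\Big|e(\rho_\uparrow,\rho_\downarrow)-2\pi(\rho_\uparrow^2+\rho_\downarrow^2)-4\pi\rho_\uparrow\rho_\downarrow\sum_{n=1}^Kc_n(\kappa)g^n\Big|\le C\rho_\uparrow^2g^{K+1}.\tag{1.3}$$
*With $\Gamma$ denoting Euler's constant, the first two coefficients are*
$$c_1=1,\qquad c_2(\kappa)=\Gamma-2\log2+\frac12+\frac\kappa4.\tag{1.4}$$

The proof gives each $c_n$ as a limit of finite combinations of Feynman integrals. We do not evaluate these limits for $n\ge3$, and we do not claim that the series converges.

The second order term for equal densities was studied in [B, ERZ], and the third order term was calculated in [BBFM]. For unequal densities see [POB]. These calculations are not rigorous. Lieb, Seiringer and Solovej [LSS] proved the first order term. Recently Hainzl, Saxler and Seiringer [HSS] proved an upper bound to second order, with error $O(\rho_\uparrow^2g^3\log^2g)$, and conjectured the matching lower bound. For $\kappa$ bounded away from zero, the case $K=2$ of (1.3) contains that lower bound and removes the logarithms. To our knowledge, no term beyond the second has been established before, as an upper or as a lower bound. In three dimensions, the second order formula of Huang and Yang was proved in [GHNS].

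Our starting point is an idea of Fournais, Girardot, Junge, Morin and Olivieri [FGJMO] for the planar Bose gas. To resolve the energy to a power of $g$, it suffices to study boxes whose particle number is a power of $1/g$. In such a box, crude estimates allow $v$ to be exchanged for a weak potential of much longer range and equal scattering length. In [FGJMO], and then in [HSS], the exchange is made by a Jastrow factor and yields upper bounds. We make it in both directions and to any power of $g$. We then treat the weak potential by a convergent multiscale expansion.

**Notation.** By scaling we set $k_\uparrow=1$, so that $a=e^{-1/g}$. We write $\rho=(\rho_\uparrow,\rho_\downarrow)$ and $\mu\cdot N=\sum_\sigma\mu_\sigma N_\sigma$, and use the maximum norm on $\mathbb C^2$. Constants $C,c$ may depend on the fixed parameters of a statement and on $\kappa_0$. They do not depend on $g$, $L$ or the temperature $T=1/\beta$.

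## 2 – Strategy of the proof

### 2.1 – The two main estimates

An *interaction* is a triple $(v_{\uparrow\uparrow},v_{\uparrow\downarrow},v_{\downarrow\downarrow})$ of radial potentials with values in $[0,\infty]$. Its scattering length is that of $v_{\uparrow\downarrow}$. The pressure at zero temperature is
$$p_v(\mu)=-\lim_{L\to\infty}L^{-2}\inf\operatorname{spec}(H_v-\mu\cdot N).$$
We use the standard facts that $e$ is convex and that $p_v$ is its Legendre transform [Ru, Ro].

**Theorem 2.1.** *Let $\bar\mu>0$. If two interactions $v,w$ vanish for $|x|>b$ and have the same scattering length, then $|p_v(\mu)-p_w(\mu)|\le Cb^{1/160}$ for $|\mu|\le\bar\mu$.*

Our soft interaction acts only between opposite spins. It equals $\lambda w_T$, where
$$w_T=4T^{-2}\,\mathbb 1_{\{|x|\le T\}}.$$
The small parameter $T$ serves both as its range and as an auxiliary temperature. On the torus $\mathbb T_L$ of side $L$, put
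$$p_{T,L}(\lambda,\mu)=(\beta L^2)^{-1}\log\operatorname{Tr}e^{-\beta(H_{\lambda w_T}-\mu\cdot N)}.$$

**Theorem 2.2.** *Let $0<\eta\le1/16$. For all small $T$ there are holomorphic functions $\mu_T,P_T,\rho_T$ on the disc $|\lambda|<T^\eta$, bounded by $C$, such that for $0\le\lambda<T^\eta$ the vector $\mu_T(\lambda)$ is real and*
$$\lim_{L\to\infty}p_{T,L}(\lambda,\mu_T(\lambda))=P_T(\lambda),\qquad\lim_{L\to\infty}(\nabla_\mu p_{T,L})(\lambda,\mu_T(\lambda))=\rho_T(\lambda).$$
*Moreover, $|\rho_T(\lambda)-\rho|\le CT^{1/8}$ on the whole disc.*

The proofs are organized as follows.

1. Section 3 proves Theorem 2.1. We cut out the configurations with two close pairs, and rebuild the wave function near each remaining collision.
2. Section 4 integrates out the high momenta of the soft model. No ultraviolet cutoff remains afterwards.
3. Section 5 treats momenta near the Fermi circles by the sector method of [FMRT], developed in [DR, FKT, BGM]. Those works use a fixed ultraviolet cutoff or a lattice, so we give the argument in full. It is short because we can afford to lose a small power of $T$.
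4. Section 6 proves the bound on $\rho_T-\rho$, which is a quantitative form of Luttinger's theorem [Lu].

We never have to bound Feynman integrals uniformly in $T$. Their limits exist because, as $T$ varies, all the soft models approximate the same function $e$.

### 2.2 – Proof of Theorem 1.1

*Step 1: choice of the coupling.* Inside its support, the scattering solution of $\lambda w_T$ is a multiple of the Bessel function $I_0(\sqrt{2\lambda}|x|/T)$. Hence
$$\frac1{\log(T/a(\lambda w_T))}=s(\lambda):=\frac{\sqrt{2\lambda}\,I_1(\sqrt{2\lambda})}{I_0(\sqrt{2\lambda})}=\lambda-\frac{\lambda^2}4+\cdots.$$
The scattering length is therefore $e^{-1/g}$ when $\lambda$ equals
$$\lambda_T(g):=s^{-1}\Big(\frac g{1-g\log\beta}\Big)=g+\Big(\log\beta+\frac14\Big)g^2+\cdots.\tag{2.1}$$
For small $T$, the function
$$F_T(g):=\mu_T(\lambda_T(g))\cdot\rho-P_T(\lambda_T(g))$$
is holomorphic and bounded by $C$ on $|g|<T^\eta/2$. It does not depend on $v$.

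*Step 2: approximation of the energy.* We claim that every $v$ satisfying (1.2) obeys
$$|e(\rho)-F_T(g)|\le CT^{1/160}\qquad\text{if }0<g\le T^\eta/4.\tag{2.2}$$
In this range $a$ is smaller than every power of $T$. Let $v'=v\mathbb 1_{\{|x|\le T\}}$ have scattering length $a'=e^{-1/g'}$. By [FGJMO, Section 3.2],
$$0\le\frac{4\pi}{\log(T/a)}-\frac{4\pi}{\log(T/a')}\le\int_{|x|>T}v(x)\frac{\log^2(|x|/a)}{\log^2(T/a)}\,dx.$$
Thus $0\le g-g'\le T$, and Cauchy's estimate gives $|F_T(g)-F_T(g')|\le CT^{1-\eta}$.

Take $\lambda=\lambda_T(g')$, and let $\mathcal G\le0$ be the lowest eigenvalue of $H_{\lambda w_T}-\mu\cdot N$ on $\mathbb T_L$. This operator is at least $(1-T)\mathcal G+T(H_0-\mu\cdot N)$. Hence $0\le p_{T,L}+\mathcal G/L^2\le CT$. Combining this with Theorem 2.1 and Lemmas 3.1 and 3.2 below, we find for bounded $\mu$
$$\limsup_{L\to\infty}|p_v(\mu)-p_{T,L}(\lambda,\mu)|\le CT^{1/160}.\tag{2.3}$$

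The lower bound in (2.2) now follows from $e(\rho)\ge\mu_T\cdot\rho-p_v(\mu_T)$. For the upper bound, confine each particle to its own small box to see that $0\le e\le C$ on $[0,1/2\pi]^2$. So $e$ has a subgradient $\mu'$ at $\rho$ with $|\mu'|\le C$. By (2.3) and the convexity of $p_{T,L}$,
$$e(\rho)=\mu'\cdot\rho-p_v(\mu')\le F_T(g')+(\mu'-\mu_T)\cdot(\rho-\rho_T)+CT^{1/160}.$$
This proves (2.2).

*Step 3: the expansion.* We use a polynomial comparison in the manner of Campanato [Ca]. Choose $\eta=1/(320(K+2))$ and put $t=T^{2\eta}$. The error in (2.2) is then $Ct^{K+2}$, and $F_T$ is holomorphic for $|g|<\sqrt t/2$. Its Taylor coefficients $f_n(t)$ therefore satisfy
$$\Big|e(\rho)-\sum_{n=0}^{2K+3}f_n(t)g^n\Big|\le Ct^{K+2},\qquad0<g\le t.\tag{2.4}$$
Apply this to hard discs, for $t$ and for $t'\in[t/2,t]$. The two polynomials differ by at most $Ct^{K+2}$ on $(0,t/2]$. Rescaling and using the equivalence of norms on polynomials of bounded degree, we get
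$$|f_n(t)-f_n(t')|\le Ct^{K+2-n}.$$
Now sum over dyadic values of $t$. For $n\le K+1$ there is a bounded limit $f_n$, with $|f_n(t)-f_n|\le Ct^{K+2-n}$. For the other $n$ we have $|f_n(t)|\le Ct^{K+2-n}|\log t|$. Setting $t=g$ in (2.4) gives
$$e(\rho)=\sum_{n\le K}f_ng^n+O(g^{K+1})$$
for every admissible $v$. The $f_n$ are the asymptotic coefficients of the hard disc energy, so they depend only on $\kappa$. Appendix A computes $f_0,f_1,f_2$. ∎

## 3 – Replacement of the potential

### 3.1 – Localization to boxes

Let $\mathcal G_L(\mu)$ and $\mathcal G^D_s(\mu)$ be the lowest eigenvalues of $H_v-\mu\cdot N$ on $\mathbb T_L$ and in a Dirichlet box of side $s$. Throughout this section $|\mu|\le\bar\mu$.

**Lemma 3.1.** *If $v$ has range at most $1$ and $s,L$ are large, then*
$$|p_v+s^{-2}\mathcal G_s^D|\le Cs^{-1/2},\qquad|p_v+L^{-2}\mathcal G_L|\le CL^{-1/4}.$$
*In a minimizing state, the particle number and the energy are at most $C$ times the area.*

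*Proof.* Both eigenvalues lie between the value for the free gas and $0$, and both are concave in $\mu$. Their Lipschitz constants on bounded sets are therefore at most $C$ times the area. This bounds the particle number, and then the energy.

Packing the torus with boxes separated by unit corridors gives $\mathcal G_L\le\lfloor L/(s+1)\rfloor^2\mathcal G_s^D$.

For the converse, take a partition $\sum_k\chi_k^2=1$ of the torus by $\lceil L/(s-\sqrt s)\rceil^2$ functions. Choose them supported in squares of side $s$, with $\sum_k|\nabla\chi_k|^2\le C/s$. Apply the IMS formula to the products $\prod_i\chi_{k_i}(x_i)$, and drop the interaction between particles with different labels $k_i$. The localized functions remain antisymmetric in particles with equal label and spin. Hence
$$\mathcal G_L(\mu)\ge\lceil L/(s-\sqrt s)\rceil^2\,\mathcal G_s^D\big(\mu+(C/s,C/s)\big).$$
It follows that $|L^{-2}\mathcal G_L-s^{-2}\mathcal G_s^D|\le Cs^{-1/2}$ for all $L\ge s^2$, which implies both estimates. ∎

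**Lemma 3.2.** *If $v'$ has range at most $1$ and $0\le v-v'\le T(1+|x|)^{-2-\eta_0}$, then $0\le p_{v'}-p_v\le CT^{1/5}$.*

*Proof.* Tile the plane with copies of a minimizer for $v'$ in a Dirichlet box of side $s$, with unit corridors. Each box holds at most $Cs^2$ particles, so the tail costs at most $CTs^4$ per box. Thus $p_v\ge p_{v'}-Cs^{-1/2}-CTs^2$. Take $s=T^{-2/5}$. ∎

### 3.2 – Comparison at fixed particle number

**Lemma 3.3.** *Let $v,w$ be as in Theorem 2.1. Let $E_v,E_w$ be their ground state energies for given $N_\uparrow,N_\downarrow$ on a torus of side at least $4$, and let $X\ge\max(1,N_\uparrow+N_\downarrow,E_v)$. There are universal $c,C$ such that $X^7b^{2/5}\le c$ implies*
$$E_w\le E_v+CX^7b^{2/5}.$$

*Proof.* Put $d=b^{1/5}$. Let $Q_v$ be the quadratic form of $H_v$, and let $\Psi$ be a real normalized ground state. Since antisymmetrization commutes with $H_v$, the weak eigenvalue equation holds against all test functions of finite energy, regardless of their symmetry. Let $\vartheta$ be the piecewise linear function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$.

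*Step 1: at most one close pair.* The Feynman–Kac formula gives $|\Psi|\le e\cdot e^{\Delta/X}|\Psi|$. Given two different pairs, choose from each a particle that does not belong to the other. In these four variables, the squared norm of $e^{\Delta/X}:L^2\to L^\infty$ is at most $CX^2$. The probability that both pair distances are below $2d$ is therefore at most $CX^2d^4$.

Let $m$ be the second smallest pair distance, or $\infty$ if there is none. Set $\Theta=\vartheta(m/d)$ and $\Psi_1=\Theta\Psi$. Then
$$\|\Psi_1\|^2\ge1-CX^6d^4,\qquad Q_v[\Psi_1]=E_v\|\Psi_1\|^2+\int|\nabla\Theta|^2\Psi^2\le E_v+CX^6d^2.\tag{3.1}$$

*Step 2: derivatives along a collision.* Fix a pair $\alpha=\{i,j\}$. Near its collision set, use the coordinates $x=x_i-x_j$ and $y$, where $y$ consists of the midpoint and the other particles. We normalize $\nabla_y$ so that
$$|\nabla\Psi|^2=2|\nabla_x\Psi|^2+|\nabla_y\Psi|^2.$$
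Translations in $y$ are defined on the whole configuration space and preserve the potential $v_\alpha$ of this pair.

Let $m_\alpha$ be the smallest distance among the other pairs, and put $\zeta=\vartheta(2m_\alpha/d)$. Only $v_\alpha$ acts near the support of $\zeta$. So a difference quotient $u$ of $\Psi$ in a $y$-direction solves the eigenvalue equation there. Testing with $\zeta^2u$ gives
$$\|\nabla(\zeta u)\|^2\le(E_v+Cd^{-2})\|u\|^2.$$
In the limit we obtain $\|\zeta\nabla_y\Psi\|_{H^1}^2\le CXd^{-2}$.

The one-dimensional Sobolev inequality gives $\int_{|x|<2d^4}|f|^2\le Cd^4\|f\|_{H^1}^2$. Also $\zeta=1$ wherever $|x|<2d^4$ and $\Theta\ne0$. Hence
$$\sum_\alpha\int_{|x|<2d^4}\big(|\nabla_y\Psi_1|^2+\Psi_1^2\big)\le CX^3d^2.\tag{3.2}$$
By averaging over radii, we can fix $R\in[d^4,2d^4]$ such that
$$\sum_\alpha R\int_{|x|=R}|\nabla_y\Psi_1|^2\le CX^3d^2.\tag{3.3}$$

*Step 3: the new state.* On the boundary of the tube $\{|x|<R\}$ of the pair $\alpha$, expand $\Psi_1=\sum_nA_n(y)e^{in\phi}$ in the polar angle of $x$. For equal spins, antisymmetry forces $A_0=0$. Inside the tube replace $\Psi_1$ by
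$$A_0(y)\varphi_w(x)+\mathbb 1_{\{|x|>b\}}\sum_{n\ne0}A_n(y)e^{in\phi}\,\frac{(|x|/b)^{|n|}-(b/|x|)^{|n|}}{(R/b)^{|n|}-(b/R)^{|n|}},\tag{3.4}$$
where $\varphi_w$ minimizes (1.1) for $w_{\uparrow\downarrow}$.

If a point $(x,y)$ of this tube also lies in another tube, then $\Psi_1(\cdot,y)$ vanishes on the whole disc $|x|\le R$, because $2R<d$. Then (3.4) vanishes there too. The replacements for different pairs are therefore compatible. They define an $H^1$ function $\Psi_2$ with the same antisymmetry as $\Psi$.

Fix $y$. The angular modes decouple, and harmonic extension minimizes the Dirichlet integral, so
$$\int_{|x|<R}\big(2|\nabla_x\Psi_1|^2+v_\alpha\Psi_1^2\big)dx\ge\frac{4\pi|A_0|^2}{\log(R/a)}+4\pi\sum_{n\ne0}|n||A_n|^2.$$
The corresponding integral for $\Psi_2$ and $w$ equals the right side with the $n$-th term multiplied by
$$\frac{1+(b/R)^{2|n|}}{1-(b/R)^{2|n|}}\le1+Cd^2\qquad(n\neq0).$$
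All radial factors in (3.4) lie in $[0,1]$, so (3.3) bounds the $y$-kinetic energy of $\Psi_2$ in the tubes. Together with (3.2), this gives
$$Q_w[\Psi_2]\le(1+Cd^2)Q_v[\Psi_1]+CX^3d^2,\qquad\|\Psi_2\|^2\ge\|\Psi_1\|^2-CX^3d^2.$$
The lemma follows from (3.1). ∎

*Proof of Theorem 2.1.* The pressures are bounded, so we may assume $b$ is small. Take $L=b^{-1/40}$. Apply Lemma 3.3 in a minimizing sector for $v$, with $X=CL^2$, so that $X^7b^{2/5}\le Cb^{1/20}$. Lemma 3.1 yields $p_w\ge p_v-Cb^{1/160}$. Now exchange $v$ and $w$. ∎

## 4 – The soft model at high momenta

### 4.1 – Effective actions

Space-time points are $x=(t,\mathbf x)\in(\mathbb R/\beta\mathbb Z)\times\mathbb T_L$, and $|x|$ is the distance to the origin. Kernels are antiperiodic in time. We use the same letter for a kernel and for its symbol $\int G(x)e^{ik_0t-i\mathbf k\cdot\mathbf x}dx$, where $k_0\in\pi T(2\mathbb Z+1)$.

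Grassmann fields $\psi(\xi)$ are indexed by a point and by a label from a finite set $I$. The label includes the spin and distinguishes $\psi$ from $\bar\psi$. An *action* is a series
$$W=\beta L^2\,\Omega(W)+\sum_{n\ge2\text{ even}}\int W_n(d\xi_1,\dots,d\xi_n)\,\psi(\xi_1)\cdots\psi(\xi_n),$$
whose coefficients are antisymmetric, translation invariant measures. Let $|W_n|_\gamma$ be the supremum of the density of the first marginal of $(1+\gamma\operatorname{diam}\{x_i\})^2|W_n|$. Put
$$\|W\|_{h,\gamma}=\sum_{n\ge2}h^n|W_n|_\gamma.$$
We write $W_2$ and $W_{\ge4}$ for the quadratic and the higher part of $W$.

For a covariance $G=\langle\psi\bar\psi\rangle$, let $e^{\Delta_G}$ be the operator that sums over Wick contractions. Define $\mathcal R_GW=\log e^{\Delta_G}e^W$. This is the sum of all connected graphs, and $\mathcal R_{G+G'}=\mathcal R_G\mathcal R_{G'}$ as formal series. We say that $G$ has *Gram constant* $h$ if its entries are scalar products of vectors of norm at most $h$.

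**Lemma 4.1.** *Let $G$ have Gram constant $h$, and let*
$$\mathfrak c=\sup_\xi\int(1+\gamma|x-x'|)^2|G(\xi,\xi')|\,d\xi',\qquad q=\mathfrak ch^{-2}\|W\|_{3h,\gamma}.$$
*If $q\le1/4$, the series for $W'=\mathcal R_GW$ converges absolutely, and*
$$\|W'-W_2\|_{h,\gamma}\le\|W_{\ge4}\|_{3h,\gamma}+q\|W\|_{3h,\gamma},\qquad|\Omega(W')-\Omega(W)|\le2|I|\,\|W\|_{3h,\gamma}.$$

*Proof.* By the tree formula [AR, SW], the part of $W'$ of degree $p$ in $W$ is
$$\frac1{p!}\sum_{\mathcal T}\int d\mathbb P_{\mathcal T}(S)\prod_{\{i,j\}\in\mathcal T}\Delta_{ij}\;e^{\Delta_{S\otimes G}}\,W(\psi_1)\cdots W(\psi_p)\Big|_{\psi_i=\psi}.$$
Here $\mathcal T$ runs over the trees on $\{1,\dots,p\}$, and $\Delta_{ij}$ contracts one field of copy $i$ with one of copy $j$. The probability measure $\mathbb P_{\mathcal T}$ is supported on positive semidefinite matrices with unit diagonal.

The covariance $S\otimes G$ also has Gram constant $h$. By Gram's inequality, a leg not used by the tree costs $h$ if it is contracted, and it has weight $h$ if it stays external. The diameter weight is bounded by the product of the weights of the vertices and tree lines. Integrating from the leaves gives a factor $\mathfrak c$ per line.

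There are $(p-2)!/\prod(d_i-1)!$ trees with degrees $d_i$, and $\prod d_i\le2^{p-2}$. So for $p\ge2$ the norm is at most
$$\frac{\mathfrak c^{p-1}}{p(p-1)}\sum_{\sum d_i=2p-2}\ \prod_i\sum_nd_i\binom n{d_i}(2h)^{n-d_i}|W_n|_\gamma\le\frac{2^{p-2}q^{p-1}}{p(p-1)}\|W\|_{3h,\gamma}.$$
These bounds sum to at most $q\|W\|_{3h,\gamma}$. The term $p=1$ is $W_2+e^{\Delta_G}W_{\ge4}$ up to a constant, and Gram's inequality bounds it in the same way. For the constant term, we also integrate over the root and sum over its label. ∎

We will often use Vitali's theorem in this form: uniformly bounded holomorphic functions from a polydisc to a Banach space converge locally uniformly if their Taylor coefficients converge.

### 4.2 – The perturbation series

Write $\mu_\sigma=k_\sigma^2+\nu_\sigma$. The free covariance is $1/D$, with $D=-ik_0+|\mathbf k|^2-k_\sigma^2$; the spin index is usually suppressed. The bare action is
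$$\mathcal V=\mathcal V_2-\lambda\int w_T(\mathbf x-\mathbf y)\,(\bar\psi_\uparrow\psi_\uparrow)(t,\mathbf x)\,(\bar\psi_\downarrow\psi_\downarrow)(t,\mathbf y),\qquad\mathcal V_2=\sum_\sigma\nu_\sigma\int\bar\psi_\sigma\psi_\sigma.$$

Fix a smooth nonincreasing $\theta$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. Let $U$ be the antiperiodization of $\mathbb 1_{\{t>0\}}\theta(t)e^{t(\Delta+k_\sigma^2)}$. Its symbol is
$$U=\frac{1-\varpi(D)}D,\qquad\varpi(D)=-\int\theta'(t)e^{-tD}dt,\qquad\varpi(0)=1.$$
Thus $(1-\chi)/D-U$ is a Schwartz function whenever $\chi\in C_c^\infty$ equals $1$ near $D=0$. Since $|k_0|\ge\pi T$, this covers $1/D$ itself. Let $U^{(m)}$ be obtained from $U$ by replacing $\theta(t)$ with $\theta(t)-\theta(t/\tau_m)$, where $\tau_m=2^{-13m}$.

**Lemma 4.2.** *Fix $T$ and a connected graph with vertices from $\mathcal V$. Let its covariance be $U$ plus a term with a Schwartz symbol that is radial in $\mathbf k$. Then the kernel of the graph has finite norm, and is the norm limit of the kernels obtained with $U^{(m)}$ in place of $U$. As $L\to\infty$, vacuum graphs per unit volume converge, and two-legged kernels converge in norm to rotation invariant limits.*

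For the last statement we identify $\mathbb T_L$ with $[-L/2,L/2)^2$.

*Proof.* Fix the vertex times and represent time differences in $(0,\beta]$. Around a fermion loop with $n$ lines they add up to at least $\beta$. So one line has time difference at least $\beta/n$, and the covariance is bounded on that line. Remove one such line from each loop. The remaining fermion lines form a forest, which we complete to a spanning tree with lines $w_T$.

The tree lines are integrable in space against polynomial weights, uniformly in time. All other lines are bounded. Unfold the periodized tree lines to $\mathbb R^2$. The claims then follow by dominated convergence in the times and the tree variables. ∎

On a fixed torus, the kinetic energy of $n$ fermions is at least $c_Ln^2-C_L$, while the interaction is at most $4|\lambda|\beta^2n^2$ in absolute value. The partition function $Z_L(\lambda,\nu)$ is therefore holomorphic in a neighbourhood of $\{\operatorname{Re}\lambda\ge0\}\times\mathbb C^2$. The Dyson expansion and Wick's rule give, as Taylor series at the origin,
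$$Z_L(\lambda,\nu)=Z_L(0,0)\exp\big(\beta L^2\,\Omega(\mathcal R_{1/D}\mathcal V)\big).\tag{4.1}$$

### 4.3 – Integration of the high momenta

**Lemma 4.3.** *Fix $\chi$ as above and $h$ sufficiently large. Let $r=(\log\beta)^{-2}$, with $T$ small and $L\ge1$. Then $W=\mathcal R_{(1-\chi)/D}\mathcal V$ converges for $|\lambda|,|\nu|<r/4$, and*
$$\|W-\mathcal V_2\|_{h,1}\le C\big(|\lambda|+|\nu|^2\log^2\beta\big),\qquad|\Omega(W)|\le C.$$

*Proof.* Fix a cutoff $m_*$ and put $W^{[m]}=\mathcal R_{U^{(m_*)}-U^{(m)}}\mathcal V$. The slice $U^{(m)}-U^{(m-1)}$ has $\mathfrak c\le C\tau_m$. Its symbol is bounded by $C\tau_m(1+\tau_m|k_0|+\tau_m|\mathbf k|^2)^{-3}$, so it has Gram constant $h_m=h\tau_m^{-1/2}$. We prove by downward induction, with a universal $A$, that
$$h_m^{-4}\|W^{[m]}\|_{3h_m,1}\le Ar\qquad\text{for }|\lambda|,|\nu|<(1-2^{-m-1})r.\tag{4.2}$$
This holds for $m=m_*$. If it holds for $m$, then Lemma 4.1 applies with $q=O(r)$ and gives
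$$h_m^{-4}\|W^{[m-1]}\|_{h_m,1}\le2Ar.$$
We split $W^{[m-1]}$ into three parts.

*At least six legs.* Passing to the norm in (4.2) at index $m-1$ multiplies these terms by at most $3^6\,2^{-13}<1/8$. They contribute at most $Ar/4$.

*Two or four legs, and degree at least $\beta/\tau_{m-1}$ in $(\lambda,\nu)$.* The polydisc shrinks by a factor at most $1-2^{-m-1}$. By Cauchy's estimate, these terms contribute at most
$$CAr\,2^m\exp(-\beta2^{12m-14}).$$
This is below $Ar/4$ for large $\beta$.

*Two or four legs, and smaller degree.* Every line advances time by an amount in $(0,\tau_{m-1}]$. With so few vertices, a nonzero graph cannot contain a directed cycle. It is therefore either a chain of $\nu$-vertices, or a ladder in which two paths of opposite spin pass through all the $\lambda$-vertices in the same order.

Before periodization, a weighted line is at most $Ce^{-2t}e^{2t\Delta}(\mathbf x)$. After summing over $\nu$-insertions it is at most $Ce^{-t}e^{2t\Delta}(\mathbf x)$. Each rung after the first, together with its two incoming lines, thus costs at most
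$$C|\lambda|\int_0^\infty e^{-2t}\min(\beta^2,1+t^{-1})\,dt\le C|\lambda|\log\beta\le\tfrac12.$$
All chains and ladders together contribute at most $Cr$, with $C$ universal. Taking $A\ge2C$ proves (4.2).

Every vacuum graph contains a directed cycle. By Lemma 4.1 and Cauchy's estimate, the increments of $\Omega$ are therefore at most $Ch_m^42^m\exp(-\beta2^{12m-14})$, which is summable.

Lemma 4.2 and Vitali's theorem let us take $m_*\to\infty$. We then apply Lemma 4.1 once more, to the fixed Schwartz covariance $(1-\chi)/D-U$. This gives $\|W\|_{h,1}\le Cr$ and $|\Omega(W)|\le C$ for $|\lambda|,|\nu|<r/2$. Up to a constant, the linear part of $W$ is $\mathcal V_2+O(|\lambda|)$. Cauchy's estimate bounds the rest by $C(|\lambda|+|\nu|)^2/r$. ∎

## 5 – The soft model near the Fermi circles

### 5.1 – Scales and sectors

Let $M$ be a large constant and $\gamma_j=M^{-j}$. Let $J$ be the last index with $\gamma_J\ge T$. For $j\ge1$ define
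$$\mathcal S_j=\{|D|\le\gamma_j\},\qquad\chi_j=\theta(2|D|/\gamma_j),\qquad G_j=(\chi_j-\chi_{j+1})/D,$$
$$W^{(j)}=\mathcal R_{(1-\chi_j)/D}\mathcal V,\qquad\Omega_j=\Omega(W^{(j)}).$$
Then $W^{(j+1)}=\mathcal R_{G_j}W^{(j)}$. The function $\chi_{J+1}$ vanishes at all allowed frequencies, so $\Omega_{J+1}$ is the series in (4.1).

Choose a smooth partition $\sum_s\zeta_{j,s}^2=1$ of the circle. Its elements are translates of one function that varies on the scale $\sqrt{\gamma_j}$. Their supports have length at most $\sqrt{\gamma_j}$, and their spacing is comparable to $\sqrt{\gamma_j}$. The *sector* $s$ is the support of
$$P_{j,s}=\theta(|D|/2\gamma_j)\,\zeta_{j,s}(\arg\mathbf k).$$
Let $k_\parallel,k_\perp$ be the components of $\mathbf k$ along and across its central direction. In the coordinates
$$\big(k_0/\gamma_j,\ (k_\parallel-k_\sigma)/\gamma_j,\ k_\perp/\sqrt{\gamma_j}\big),\tag{5.1}$$
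the symbol $P_{j,s}$ has bounded support and bounded derivatives. Hence
$$\int(1+\gamma_j|x|)^2|P_{j,s}(x)|\,dx\le C,\tag{5.2}$$
with $C$ independent of $M$.

Let $\Pi_jW$ be the action obtained by substituting $\psi=\sum_sP_{j,s}\psi_s$, with reflected multipliers for $\bar\psi$. The sector becomes part of the label, so $|I|\le C\gamma_j^{-1/2}$. The identity $\sum_sP_{j,s}^2=1$ on $\mathcal S_j$ has two consequences.

- $\Pi_j\mathcal R_{G_j}W$ is obtained from $\Pi_jW$ by integrating with the covariance $(P_{j,s}G_jP_{j,s'})_{s,s'}$.
- $\Pi_{j+1}W$ is obtained from $\Pi_jW$ by convolving each leg with $P_{j+1,s'}P_{j,s}$ and summing over $s$.

The symbols $\gamma_jP_{j,s}G_jP_{j,s'}$ have bounded derivatives in the coordinates (5.1), with bounds depending on $M$. Each sector meets $O(1)$ others. So for large $L$ this covariance has
$$\mathfrak c\le C\gamma_j^{-1},\qquad\text{Gram constant }h_j:=A_1\gamma_j^{3/4},\tag{5.3}$$
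where $A_1$ is a constant. We use the norms
$$\mathcal N_j(W)=\gamma_j^{-5/2}\|\Pi_jW\|_{3h_j,\gamma_j},\qquad\mathcal N_j'(W)=\gamma_j^{-5/2}\|\Pi_jW\|_{h_j,\gamma_j}.$$

The next lemma is a version of the sector counting of [FMRT, FKT] for two circles.

**Lemma 5.1.** *There is $A_0$, independent of $M$, such that*
$$\mathcal N_{j+1}(W_{\ge4})\le A_0\log M\;\mathcal N_j'(W_{\ge4}).$$

*Proof.* Constants in this proof do not depend on $M$. Fix $n$ sectors of scale $j$, and a sector of scale $j+1$ for the first leg. Count the choices of the other fine sectors that meet their coarse sectors and are compatible with momentum conservation. Let $\#_n$ be the largest such count. By (5.2),
$$|(\Pi_{j+1}W)_n|_{\gamma_{j+1}}\le C^n\#_n|(\Pi_jW)_n|_{\gamma_j}.$$
The ratio of the two norms on $n$-legged terms is thus at most $C^nM^{5/2-3n/4}\#_n$.

A coarse sector meets $O(\sqrt M)$ fine sectors, and conservation leaves $O(n)$ choices for the last leg. So $\#_n\le C^nM^{(n-2)/2}$. For $n\ge6$ and $M$ large, the ratio is at most $C^nM^{(6-n)/4}\le C^6$. It remains to show that
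$$\#_4\le C\sqrt M\log M.$$

Put $l=\sqrt{\gamma_{j+1}}$ and $\mathbf e(\phi)=(\cos\phi,\sin\phi)$. Let $\phi_i$ be the central angles of the fine sectors, reflected for the fields $\bar\psi$, and let $r_i\in\{k_\uparrow,k_\downarrow\}$ be their radii. Conservation requires
$$\sum_{i=1}^4r_i\mathbf e(\phi_i)=\sum_{i=1}^4O(l)\,\mathbf e(\phi_i)^\perp+O(l^2).\tag{5.4}$$
Let $z=\max_{i,i'\ge2}|\sin(\phi_i-\phi_{i'})|$. By (5.4), $|\sin(\phi_1-\phi_i)|\le C(z+l)$ for all $i$. So there are $O(1)$ choices with $z\le10l$.

As the fine sectors vary within the coarse ones, $z$ varies by $O(\sqrt Ml)$. The remaining choices therefore fall into $O(\log M)$ classes $Z\le z<2Z$ with $Z\ge10l$.

Fix a class. By symmetry assume that the legs $3,4$ attain the maximum. Fix also one of the $O(\sqrt M)$ values of $\phi_2$. By (5.4), the vector $r_3\mathbf e(\phi_3)+r_4\mathbf e(\phi_4)$ lies in a fixed rectangle with side $CZl$ along $\mathbf e(\phi_1)$ and side $Cl$ across it. This remains true on disjoint squares of side $cl$ around the admissible points $(\phi_3,\phi_4)$.

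On these squares the map $(\phi_3,\phi_4)\mapsto r_3\mathbf e(\phi_3)+r_4\mathbf e(\phi_4)$ is at most two-to-one, and its Jacobian is at least $cZ$. Comparing areas shows that there are $O(1)$ squares. ∎

We now fix $M$ so large that $B:=2A_0\log M$ satisfies $2\le B\le M^{\eta/4}$. From here on, constants may depend on $M$.

### 5.2 – The quadratic terms

In this subsection $L=\infty$, and $\mathcal S_0$ is the whole momentum space. We say that a function $\delta$ on $\mathcal S_i$ has *size $u$ at scale $i$* if it is radial in $\mathbf k$ and the following holds. For every direction there is a measure $\tilde\delta$ with
$$\int(1+\gamma_i|x|)^2|\tilde\delta|(dx)\le u\gamma_i,$$
whose symbol equals $\delta$ at the points of $\mathcal S_i$ within an angle $\sqrt{\gamma_i}$ of that direction. For $i<J$ put
$$\ell\delta=\tfrac12\sum_\pm\delta\big(\pm\pi T,\,k_\sigma\mathbf e(0)\big).$$

**Lemma 5.2.** *Let $\delta$ have size $u$ at scale $i$, let $i<j\le J$, and let $P=P_{j,s}P_{j,s'}$. The kernel $\mathcal K$ with symbol $P(\delta-\ell\delta)$ satisfies*
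$$\int(1+\gamma_j|x|)^2|\mathcal K(x)|\,dx\le Cu\gamma_j.$$

*Proof.* Take the measure for the direction $\mathbf e(0)$, restricted to $-\beta/2<t\le\beta/2$. Let $F(k_0,r)$ be its Fourier transform at $(k_0,r\mathbf e(0))$, for all real $k_0,r$. Then $|\partial^\alpha F|\le u\gamma_i^{1-|\alpha|}$ for $|\alpha|\le2$. By rotation invariance, $\delta(k)=F(k_0,|\mathbf k|)$ at the allowed frequencies.

Since $T\le\gamma_j$, the function $F(k_0,|\mathbf k|)-\ell\delta$ and its first two derivatives in the coordinates (5.1) are $O(u\gamma_j)$ on bounded sets of those coordinates. Functions in $H^2(\mathbb R^3)$ have integrable Fourier transforms, and antiperiodization does not increase the $L^1$ norm. Hence $\|\mathcal K\|_1\le Cu\gamma_j$.

To include the weight, replace it by the comparable function
$$m(x)=1+\gamma_j^2\big(|\mathbf x|^2+\beta^2\sin^2(\pi t/\beta)\big).$$
Multiplication by $m$ acts on symbols through a Laplacian in $\mathbf k$ and a second difference of step $2\pi T$ in $k_0$. The symbol of $mP$ therefore has bounded support and derivatives in (5.1), and it is still supported in $\mathcal S_i$. The preceding argument gives $\|(mP)*(\tilde\delta-\ell\delta)\|_1\le Cu\gamma_j$, where $\tilde\delta$ now belongs to the direction of $s$.

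Finally,
$$|m(x)-m(x-y)|\le C\,m(x-y)\,\frac{\gamma_j}{\gamma_i}(1+\gamma_i|y|)^2.$$
So $m\mathcal K$ differs from $(mP)*(\tilde\delta-\ell\delta)$ by at most $Cu\gamma_j$ in $L^1$. ∎

### 5.3 – The induction over scales

Set $u_j=B^jT^{\eta/2}$, so that $u_j\le T^{\eta/4}$ for $j\le J$. Set $R_j=8A_2u_j\gamma_j$. The constants $A_2\ge1$ and $A_3$ are chosen in the next proof, in that order, and $T$ is taken small afterwards.

**Proposition 5.3.** *There are neighbourhoods $\mathcal D_0\supset\dots\supset\mathcal D_J$ of $(\lambda,\nu)=0$ and holomorphic maps $\nu_j:\mathcal D_j\to\mathbb C^2$, all independent of $L$, with the following properties.*

1. *We have $\nu_0=\nu$. Each $\nu_j$ vanishes at the origin and has real Taylor coefficients. The map $(\lambda,\nu_j)$ is a biholomorphism from $\mathcal D_j$ onto $\{|\lambda|<T^\eta,\ |\nu_j|<R_j\}$.*
2. *Let $j\ge1$. On each smaller concentric polydisc in these coordinates, and for all large $L$, the series $\Pi_jW^{(j)}$ defines a holomorphic function with*
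$$\mathcal N_j(W^{(j)}_{\ge4})\le u_j,\qquad\mathcal N_j(W_2^{(j)})\le A_3u_j.\tag{5.5}$$
*The series $\Omega_{j+1}$ is also holomorphic there, and*
$$|\Omega_{j+1}-\Omega_j|\le Cu_j\gamma_j^2.\tag{5.6}$$

*Proof.* Property 1 defines $\mathcal D_0$. Assume that property 1 and (5.5) hold up to the index $j$.

*Step 1: one integration.* Let $j\ge1$. By (5.3), Lemma 4.1 applies with $q\le C(1+A_3)u_j$. It gives (5.6) and, for small $T$,
$$\mathcal N_j'(W^{(j+1)}-W_2^{(j)})\le u_j+C(1+A_3)^2u_j^2\le2u_j.\tag{5.7}$$
If $j=J$ we are done. Otherwise Lemma 5.1 gives the first bound in (5.5) at the index $j+1$.

By Lemma 4.2 and Vitali's theorem, the sectorized quadratic parts of $W^{(j)}$ and $W^{(j+1)}$ converge in norm as $L\to\infty$, locally uniformly on $\mathcal D_j$. Let $\delta_j$ be the limiting symbol of $W_2^{(j+1)}-W_2^{(j)}$ on $\mathcal S_j$, one for each spin. It is recovered from its sectorized form by multiplying with $P_{j,s}P_{j,s'}$ and summing. It is radial because its Taylor coefficients are.

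Restrict this sum to the $O(1)$ sectors near a given direction. Then (5.2) and (5.7) show that $\delta_j$ has size $A_2u_j$ at scale $j$, with $A_2$ independent of $A_3$.

For $j=0$, let $\delta_0$ be the limiting symbol of $W_2^{(1)}-\mathcal V_2$. On $\mathcal D_0$, Lemma 4.3 gives
$$\|W^{(1)}-\mathcal V_2\|_{h,1}\le Cu_0^2\log^2\beta=o(u_0).$$
We also have $\mathcal N_1\le C\|\cdot\|_{h,1}$ for a large fixed $h$. So the same conclusions hold for $j=0$.

*Step 2: the next domain.* Define
$$\nu_{j+1}=\nu_j+\ell\delta_j,\qquad\mathcal D_{j+1}=\mathcal D_j\cap\{|\nu_{j+1}|<R_{j+1}\}.$$
All covariances are real in position space. Together with rotation invariance, this makes the Taylor coefficients of $\ell\delta_j$ real.

We have $|\ell\delta_j|\le R_j/8$. By Cauchy's estimate, $\ell\delta_j$ has Lipschitz constant at most $1/4$ in $\nu_j$ on $|\nu_j|\le R_j/2$. Since $R_{j+1}\le R_j/4$, every point of $\mathcal D_{j+1}$ satisfies
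$$|\nu_j|<3R_j/8.\tag{5.8}$$
The contraction principle now gives property 1 at the index $j+1$.

*Step 3: the quadratic bound.* At $L=\infty$, the symbol of $W_2^{(j+1)}$ on the sectors of scale $j+1$ is
$$\nu_{j+1}+\sum_{i\le j}(\delta_i-\ell\delta_i).$$
On $\mathcal D_{j+1}$, Lemma 5.2 bounds its norm $\mathcal N_{j+1}$ by $CA_2\sum_{i\le j+1}u_i\le2CA_2u_{j+1}$. Choose $A_3=4CA_2$. The convergence in Step 1 then gives the second bound in (5.5) for large $L$. ∎

Define $\nu(\lambda)$ by the equation $\nu_J=0$. It is holomorphic for $|\lambda|<T^\eta$, real for real $\lambda$, and satisfies $\nu(0)=0$ and $|\nu(\lambda)|\le1$. Moreover,
$$\{|\lambda|<T^\eta,\ |\nu-\nu(\lambda)|<u_0\gamma_j\}\subset\mathcal D_j.\tag{5.9}$$
Indeed, (5.8) holds along the curve $\nu=\nu(\lambda)$ at every index. By induction and the Lipschitz bound, a displacement of $\nu$ by less than $u_0\gamma_j$ moves $\nu_i$ by at most $2^iu_0\gamma_j\le R_i/8$ for each $i\le j$.

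## 6 – The density of the soft model

### 6.1 – Luttinger's theorem

The choice $\nu=\nu(\lambda)$ keeps the Fermi radii fixed. We now show that it also keeps the densities almost fixed. As in Luttinger's argument [Lu], the reason is that vacuum graphs are invariant under a shift of the frequency. See [PFKT] for a proof of his theorem within formal perturbation theory.

**Lemma 6.1.** *For $\lambda$ in a compact subset of $\{|\lambda|<T^\eta\}$ and all large $L$,*
$$|\nabla_\nu\Omega_{J+1}(\lambda,\nu(\lambda))-\nabla_\nu\Omega_{J+1}(0,0)|\le CT^{1/8}.$$

*Proof.* Choose $j$ with $T^{1/4}\le\gamma_j<MT^{1/4}$. By (5.6), (5.9) and Cauchy's estimate, along the curve we have
$$|\nabla_\nu(\Omega_{J+1}-\Omega_j)|\le C\sum_{i\ge j}B^i\gamma_i\le CT^{1/8}.$$
It is thus enough to prove the estimate for $\Omega_j$.

Put $\omega=2\pi T$, $f=1-\chi_j$, $f_\omega(k)=f(k_0-\omega,\mathbf k)$ and $G=f/D$. Fix a spin $\sigma$. For this spin only, replace $G$ by
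$$\tilde G=\frac{f_\omega}{D+i\omega(1-f_\omega)},$$
and let $\tilde\Omega=\Omega(\mathcal R_{\tilde G}\mathcal V)$. The difference $E=\tilde G-G$ is supported in $\mathcal S_j$. On each sector, $\gamma_j^2\omega^{-1}E$ is bounded, with bounded derivatives in (5.1). So $zE$ satisfies (5.3) for complex $|z|\le c\gamma_j/\omega$.

By Lemma 4.1, $\Omega(\mathcal R_{zE}W^{(j)})-\Omega_j$ is holomorphic in $z$ and bounded by $C\gamma_j^2$ on that disc. It vanishes at $z=0$. The Schwarz lemma at $z=1$ gives
$$|\tilde\Omega-\Omega_j|\le C\omega\gamma_j.\tag{6.1}$$

Next we claim the exact identity
$$\Omega_j(\lambda,\nu+i\omega e_\sigma)=\tilde\Omega(\lambda,\nu)+\Omega_j(0,i\omega e_\sigma),\tag{6.2}$$
where $e_\sigma$ is the unit vector of spin $\sigma$. By analytic continuation within half of the tube (5.9), it suffices to compare the coefficients of $\lambda^p$ for small $\nu$.

Summing over scales and sectors gives $\|G\|_1\le C\gamma_j^{-3/2}\le CT^{-3/8}$. The kernel $G*G$ is bounded. So at each fixed order in $\lambda$, the $\nu$-insertions can be summed absolutely for $|\nu|\le2\omega$. They replace $G$ by $G_\nu=G/(1-\nu_\sigma G)$, and likewise for $\tilde G$ and for the other spin. A direct computation gives
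$$\tilde G_\nu(k_0,\mathbf k)=G_{\nu+i\omega e_\sigma}(k_0-\omega,\mathbf k).$$
Both kernels are continuous on $(0,\beta]\times\mathbb T_L$. They therefore differ pointwise by the factor $e^{-i\omega t}$, including at equal times.

These phases cancel at each interaction vertex, which proves (6.2) for the coefficients with $p\ge1$. For $p=0$, the $\nu$-derivatives of the two sides are minus the values of the dressed covariances at $x=0$, and these agree. The two sides also agree at $\nu=0$. This proves (6.2).

Combining (6.1) and (6.2),
$$\frac{\Omega_j(\lambda,\nu(\lambda)+i\omega e_\sigma)-\Omega_j(\lambda,\nu(\lambda))}{i\omega}=\frac{\Omega_j(0,i\omega e_\sigma)-\Omega_j(0,0)}{i\omega}+O(\gamma_j).$$
Since $|\Omega_j|\le C$ on the tube (5.9), each quotient differs from the corresponding derivative by at most $C\omega(u_0\gamma_j)^{-2}\le CT^{1/2-\eta}$. ∎

### 6.2 – Conclusion: Proof of Theorem 2.2

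By Lemma 4.3 and (5.6), $|\Omega_{J+1}|\le C$. Lemma 4.2 and Vitali's theorem give a locally uniform limit $\Omega_\infty$ on $\mathcal D_J$ as $L\to\infty$.

Let $p^0$ and $\rho^0$ be the pressure and densities of the infinite free gas at temperature $T$ and chemical potentials $k_\sigma^2$. Then
$$\rho^0_\sigma=\frac T{4\pi}\log(1+e^{\beta k_\sigma^2})=\rho_\sigma+O(e^{-c\beta}).$$
Define
$$\mu_{T,\sigma}=k_\sigma^2+\nu_\sigma(\lambda),\qquad P_T=p^0+\Omega_\infty(\lambda,\nu(\lambda)),\qquad\rho_T=(\nabla_\nu\Omega_\infty)(\lambda,\nu(\lambda)).$$
For $0\le\lambda<T^\eta$ and $L$ large, both sides of (4.1) are holomorphic near the arc $\{(\lambda',\nu(\lambda')):0\le\lambda'\le\lambda\}$. They agree near the origin, hence near the whole arc. This gives the two limits in the theorem. Since $\rho_T(0)=\rho^0$, Lemma 6.1 gives the density bound. ∎

## A – Calculation of the first coefficients

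We compute the limits as $T\to0$ of the first three Taylor coefficients of $F_T$. Let $n_\sigma(p)=(1+e^{\beta(p^2-k_\sigma^2)})^{-1}$, and put
$$\Lambda_\sigma(t,q)=\int\frac{dp}{(2\pi)^2}\,n_\sigma(p)(1-n_\sigma(p+q))\,e^{-t(q^2+2p\cdot q)},\qquad S_T(q)=\int_0^{\beta/2}\Lambda_\uparrow\Lambda_\downarrow\,dt.$$
We have $\hat w_T(q)=4\pi\phi(T|q|)$, with $\phi(r)=2J_1(r)/r$. Wick's rule and the symmetry $t\mapsto\beta-t$ give, up to terms of degree three,
$$\Omega_\infty=\nu\cdot\rho^0-4\pi\lambda\rho^0_\uparrow\rho^0_\downarrow+\frac12\sum_\sigma\frac{\partial\rho^0_\sigma}{\partial\mu_\sigma}(\nu_\sigma-4\pi\lambda\rho^0_{-\sigma})^2+16\pi^2\lambda^2\mathcal I_T,$$
where $\mathcal I_T=(2\pi)^{-2}\int\phi(T|q|)^2S_T(q)\,dq$.

Theorem 2.2 and Cauchy's estimate give $\rho_T'(0)\to0$. As $\partial\rho^0_\sigma/\partial\mu_\sigma\to1/4\pi$, it follows that $\nu_\sigma'(0)-4\pi\rho^0_{-\sigma}\to0$. The Taylor coefficients of $\nu(\lambda)\cdot(\rho-\rho^0)$ are exponentially small. Using (2.1), we find
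$$f_0=2\pi(\rho_\uparrow^2+\rho_\downarrow^2),\qquad f_1=4\pi\rho_\uparrow\rho_\downarrow,\qquad f_2=\lim_{T\to0}\Big[f_1\Big(\log\beta+\frac14\Big)-16\pi^2\mathcal I_T\Big].\tag{A.1}$$

For $0\le t\le\beta/2$ we have
$$(1-n_\sigma)e^{-t(p^2-k_\sigma^2)}\le1,\qquad\int n_\sigma e^{t(p^2-k_\sigma^2)}dp\le\frac C{1+t}.$$
So $\Lambda_\sigma\le C/(1+t)$. Hence $S_T$ is bounded and converges pointwise to its zero temperature value $S_0$.

Let $|q|\ge16$. The region where one of the two integration variables $p,p'$ exceeds $|q|/8$ in length contributes $O(\beta e^{-c\beta q^2})$ to $S_T$. Elsewhere the factors $1-n_\sigma$ are $1+O(e^{-c\beta q^2})$, and the decay rate in $t$ is $2q\cdot(q+p+p')\ge q^2$. Thus, uniformly in $T$,
$$S_T(q)=\frac{\rho^0_\uparrow\rho^0_\downarrow}{2q^2}+O(|q|^{-3}).$$
The Weber–Schafheitlin formula [Wa, §13.41] gives
$$\int_T^\infty\phi(r)^2\,\frac{dr}r=\log(2\beta)-\Gamma+\frac14+o(1).$$
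By dominated convergence,
$$\mathcal I_T=\frac{\rho_\uparrow\rho_\downarrow}{4\pi}\Big(\log(2\beta)-\Gamma+\frac14\Big)+\int\Big(S_0(q)-\frac{\rho_\uparrow\rho_\downarrow\mathbb 1_{\{|q|>1\}}}{2q^2}\Big)\frac{dq}{(2\pi)^2}+o(1).\tag{A.2}$$

To evaluate the last integral, rotate $q$ to $(r,0)$. Write $p=(y,z)$ and $p'=(y',z')$ for points of the two Fermi discs, and $\langle\cdot\rangle$ for the uniform average over these discs. Let $m=(k_\uparrow^2-z^2)^{1/2}$ and $m'=(k_\downarrow^2-z'^2)^{1/2}$. The Pauli constraints are $r>\max(m-y,m'-y')$, and the energy denominator is $2r(r+y+y')$. Integrating in $r$ shows that the integral in (A.2) equals
$$-\frac{\rho_\uparrow\rho_\downarrow}{4\pi}\big\langle\log\max(m+y',m'+y)\big\rangle.$$

Integrate over the rectangle $|y|<m$, $|y'|<m'$. With brackets evaluated between $u=|m-m'|$ and $u=m+m'$,
$$\iint\log\max(m+y',m'+y)=\big[u^2\log u-\tfrac12u^2\big],\qquad\iint\log|y+y'|=\big[u^2\log u-\tfrac32u^2\big].$$
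The difference is $4mm'$, the area of the rectangle. Next, the mean of $\log|\cos|$ over the circle is $-\log2$. Finally, the logarithmic potential of the uniform probability measure on the unit disc is $(|p'|^2-1)/2$ at interior points. Hence
$$\big\langle\log\max(m+y',m'+y)\big\rangle=1-\log2+\langle\log|p+p'|\rangle=\frac12+\frac\kappa4-\log2.$$
Inserting this into (A.2) and (A.1) gives $f_2=4\pi\rho_\uparrow\rho_\downarrow c_2(\kappa)$, with $c_2$ as in (1.4).
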